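\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\BP}{\mathbb{P}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fM}{\mathfrak{M}}
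\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\e}{\varepsilon}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\drg}{\det R\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[One-dimensional sheaves and their derived categories]{Moduli of one-dimensional sheaves on $\BP^2$ and their derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the derived category of the moduli space of stable one-dimensional sheaves of degree $d$ on $\BP^2$ is the same for all Euler characteristics prime to $d$. The equivalences extend Arinkin's autoduality of compactified Jacobians to the whole linear system, including the non-reduced curves. They are obtained by quantizing the moduli spaces in characteristic $p$.
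\end{abstract}

\maketitle

\section{Introduction}

Correspondences between moduli spaces of sheaves on $\BP^2$ give functors between their derived categories. In positive rank, Negu\c{t} \cite{Ne} built such functors from flags of sheaves and identified their action on $K$-theory with that of a shuffle algebra. Those functors connect spaces of different dimensions. In rank zero, one may hope for equivalences. Let $M(d,\chi)$ be the moduli space of stable sheaves on $\BP^2$ which are supported on a curve of degree $d$ and have Euler characteristic $\chi$. For $\chi$ prime to $d$, it is smooth and projective of dimension $d^2+1$. Its dependence on $\chi$ is subtle:

\begin{itemize}
\item the Betti numbers do not depend on $\chi$ (Maulik--Shen \cite{MS}, as conjectured by Bousseau and Toda),

\item two of these varieties are isomorphic only if $\chi\equiv\pm\chi'$ mod $d$ (Woolf \cite{W}),

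\item the same holds for their cohomology rings (Lim--Moreira--Pi \cite{LMP}).
\end{itemize}

The first statement is the $\chi$-independence of Gopakumar--Vafa invariants for local $\BP^2$. P\u{a}durariu and Toda \cite{PT} proposed that, for Higgs bundles, $\chi$-independence comes from equivalences of categories. Toda \cite[Conjecture 1.3]{T} extended this conjecture to surfaces with nef anticanonical class. In this paper, we prove the resulting prediction for the varieties $M(d,\chi)$. Theorem \ref{thm:main} states that:
\begin{equation}
\label{eqn:intro}
D^b(M(d,\chi))\cong D^b(M(d,\chi'))\qquad\text{for all }d\text{ and all }\chi,\chi'\text{ prime to }d
\end{equation}
linearly over $|\CO(d)|$. For $d\geq 3$, this gives $\varphi(d)/2$ derived equivalent varieties, no two of which are homotopy equivalent.

Over the locus of integral curves, \eqref{eqn:intro} is Arinkin's theorem \cite{A}. Melo, Rapagnetta and Viviani \cite{MRV} extended it to reduced curves, and Toda \cite{T2,T3} has studied the corresponding statements for stacks of Higgs bundles. The obstacle has been the non-reduced curves. They carry sheaves which are nowhere cyclic, and Arinkin's construction of the Poincar\'e sheaf does not reach pairs of such sheaves. For Higgs bundles of rank two, the Poincar\'e sheaf was constructed by Li \cite{L}, and the twisted rank two case of Toda's conjecture is announced in \cite{T}.

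We do not look for a formula for the Poincar\'e sheaf at these points. We extend it by push-forward, and prove that the extension is flat by showing that it transforms very ample line bundles into vector bundles. For a line bundle of slope $p$, reduced modulo the same prime $p$, we identify the endomorphism algebra of the transform with a quantization of the moduli space. This quantization is an Azumaya algebra everywhere, which forces the transform to be locally free. When $d\equiv 2$ mod $4$, a parity obstruction appears over double curves. We get around it by a Hecke correspondence, the rank zero analogue of the simple correspondences in \cite{Ne}.

The use of Azumaya algebras of differential operators on Hitchin systems is due to Bezrukavnikov and Braverman \cite{BB}, and was developed by Groechenig \cite{G}. Our two splitting bundles are modeled on results over an open part of the Hitchin base: Bezrukavnikov--Travkin \cite{BT} at the critical level, and Travkin \cite{Tr} away from it. The passage from a kernel to an equivalence follows Bridgeland--Maciocia \cite{BM} and Arinkin \cite{A}. We do not treat Toda's conjecture for non-coprime $\chi$, or for other surfaces. The paper is organized as follows:

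\begin{itemize}
\item In Section \ref{sec:mod} we recall the moduli spaces and the Poincar\'e sheaf, and state our results

\item In Section \ref{sec:quant} we quantize the moduli stack in characteristic $p$

\item In Section \ref{sec:split} we compute the Fourier--Mukai transforms of the splitting bundles, and prove flatness

\item In Section \ref{sec:double} we construct the kernel over double curves

\item In Section \ref{sec:equiv} we prove that the kernel gives an equivalence
\end{itemize}

\section{The Moduli Space of One-Dimensional Sheaves on $\BP^2$}
\label{sec:mod}

\subsection{}
We work over $\mathbb C$, except in Sections \ref{sec:quant} and \ref{sec:split}. Twisting and duality give isomorphisms between the spaces $M(d,\chi)$ with $\chi\equiv\pm\chi'$ mod $d$, so we assume $d\geq 5$. Let $\CC\to B=|\CO(d)|$ be the universal curve. Its total space is smooth, and its fibers have arithmetic genus $g=\binom{d-1}{2}$. The \textbf{integral locus} $B^\circ\subset B$ has complement of codimension $d-1\geq 2$.

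For $\chi$ prime to $d$, the variety $M(d,\chi)$ has dimension $n=d^2+1=2g+3d-1$, carries a universal sheaf, and has Picard group $\mathbb Z^2$ \cite{LP}. The Fitting support map $\pi:M(d,\chi)\to B$ is flat of relative dimension $g$ \cite[\S2]{MS}. Its fibers over $B^\circ$ are compactified Jacobians, which are integral. The canonical bundle is trivial on the generic fiber, and is therefore pulled back from $B$.

\subsection{}
The \textbf{degree} of a pure sheaf $F$ with support in $B$ is:
\begin{equation}
\label{eqn:deg}
e=\chi(F)+g-1=\chi(F)+\frac{d(d-3)}2
\end{equation}
Let $\fM^e$ be the stack of such sheaves of degree $e$ with $\Hom(F,F(-3))=0$. It is smooth, by Serre duality. Its part over $B^\circ$ is the compactified Picard stack $\fP^e$. A sheaf on $\fM^e$ has \textbf{weight} $w$ if scalar automorphisms act on it by their $w$-th power. A universal sheaf identifies sheaves of any given weight on the stable locus with sheaves on $M(d,\chi)$, and we will not distinguish the two.

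Let $N$ be a line bundle on the universal curve, possibly after a base change. It defines a translation $t_N(F)=F\otimes N$. We will use the line bundles:
$$
\theta=\drg(F)^{-1},\qquad P_N=\drg(F\otimes N)\otimes\drg(F)^{-1}
$$
of weights $-\chi$ and $\deg N$. On the Jacobian of a smooth curve, $\theta$ is the principal polarization and $P_N$ is numerically trivial. We say that a line bundle has \textbf{class} $k\theta$ if it is numerically $k\theta$ on the geometric generic fiber. The line bundle:
\begin{equation}
\label{eqn:ample}
L=\theta^{d}\otimes P_{\CO(1)}^{\chi}
\end{equation}
has weight $0$ and class $d\theta$. It is $\pi$-ample on $M(d,\chi)$, since the relative Picard number is one.

On $\fP^{g-1}$, the bundle $\theta$ has weight $0$ and is relatively ample \cite{So}. By Kodaira vanishing:
\begin{equation}
\label{eqn:theta}
R\pi_*\theta\text{ is a line bundle on }B^\circ
\end{equation}
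In particular, a local generator does not vanish identically on any fiber.

\subsection{}
\label{sub:arinkin}
Consider pairs $(F,F')\in\fP^e\times_{B^\circ}\fP^w$. Where one of the two sheaves is invertible, we have the line bundle:
\begin{equation}
\label{eqn:poincare}
\CP=\drg(F\otimes F')\otimes\drg(\CO_C)\otimes\drg(F)^{-1}\otimes\drg(F')^{-1}
\end{equation}
of weights $(w,e)$. By \cite[Theorems A and C]{A}, its push-forward is a maximal Cohen--Macaulay sheaf $\CP$, flat over both factors. It induces an equivalence:
$$
\Phi:D^b(\fP^w)_{-e}\longrightarrow D^b(\fP^e)_w
$$
compatible with base change. The inverse has kernel $\CP^\vee[g]$, up to a line bundle from the base, and $\CP^\vee$ is also flat over both factors. Again up to line bundles from the base:
\begin{equation}
\label{eqn:swap}
\Phi(\CG\otimes P_N)=t_N^*\Phi(\CG),\qquad\Phi(t_N^*\CG)=P_N^{-1}\otimes\Phi(\CG)
\end{equation}

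Arinkin states his theorem for $e=w=0$, and the general case follows \'etale locally on $B^\circ$. Indeed, a section $\sigma$ through the smooth locus of $\CC$ identifies all the $\fP^e$ with each other. The weight one line bundle $\Delta=P_{\CO(\sigma)}$ then identifies sheaves of any weight with sheaves on a single compactified Jacobian $\bar J$. We will refer to this as \textbf{rigidifying} by $\sigma$.

\begin{theorem}
\label{thm:main}
For all $\chi,\chi'$ prime to $d$, there is a $B$-linear equivalence $D^b(M(d,\chi))\cong D^b(M(d,\chi'))$. If $d\not\equiv 2$ mod $4$, one may take as its kernel the push-forward of $\CP$ to $M(d,\chi)\times_BM(d,\chi')$, and this sheaf is flat over both factors.
\end{theorem}

\subsection{}
\label{sub:higgs}
Fix a point $o\in\BP^2$, and let $B_o\subset B$ be the affine space of curves which avoid $o$. Since $\BP^2\setminus o$ is the total space of $\CO_{\BP^1}(1)$, sheaves with support in $B_o$ are the same as \textbf{Higgs bundles} $(E,\phi:E\to E(1))$ of rank $d$ on $\BP^1$. Let $\ell$ be the line through $o$ which lies over $0\in\BP^1$. The restriction of a sheaf to $\ell$ is the vector space $E_0$ with the endomorphism $\phi_0$.

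Let $X=M(d,-1)$. Over $B_o$, define the \textbf{Hecke correspondence}:
$$
\CH=\{F_1\subset F\ :\ F\in X,\ F/F_1\text{ has length one and is supported on }\ell\}\stackrel{\rho}\longrightarrow X
$$
It parametrizes $\phi_0$-invariant hyperplanes in $E_0$. The map $(E_0,\phi_0):X\to[\mathfrak{gl}_d/GL_d]$ is smooth, because $\Ext^2(F,F(-1))=0$. Hence $\CH$ is smooth, being pulled back from a partial Grothendieck--Springer resolution. The part of $\rho^{-1}(F)$ which belongs to a point $\xi\in\ell$ is a projective space of dimension $r-1$, where $r=\dim F|_\xi$. The sheaves with a given $r\geq 1$ have codimension at least $r^2-1$ in $X$. So $\rho$ is finite away from a subset of codimension $2$ in $\CH$.

Every nonzero subsheaf of $F$ has $\chi\leq -1$. Thus the subsheaves of $F_1$ have negative slope, and its pure quotients have slope at least $-1$. It follows that $\Hom(F_1,F_1(-3))=0$, so $F_1$ defines a map $\CH\to\fM^{g-3}$.

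\subsection{}
\label{sub:z}
Let $q:Z\to\fM^e$ denote either this map, or the tautological map from the part of some $M(d,\chi)$ over $B_o$. Twisting by $\CO(1)$ if necessary, we assume $e\neq 0$. In both cases:

\begin{itemize}
\item $Z$ is smooth, and projective over $B_o$,

\item subsets of $B_o$ of codimension $\geq2$ have preimages of codimension $\geq2$,

\item the set of sheaves $q(z)$ is stable under twisting by line bundles which have degree zero on every component of the support.
\end{itemize}

Let $Y=M(d,\chi')$. Pull $\CP$ back to the part of $Z\times_BY$ over $B^\circ$, and let $\CP_Z$ be its push-forward to $Z\times_BY$. This is a coherent sheaf, since we are extending a maximal Cohen--Macaulay sheaf across a subset of codimension $\geq2$. The following result will be proved in Subsection \ref{sub:proofflat}.

\begin{theorem}
\label{thm:flat}
Let $C=\sum m_iC_i$ be a curve in $B_o$, with the $C_i$ integral and distinct. If $e$ is prime to $\gcd(m_i)$, then $\CP_Z$ is flat over $Z$ at all points above $C$.
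\end{theorem}

\begin{remark}
\label{rem:parity}
Take $Z=M(d,\chi)$, and note that $\gcd(m_i)$ divides $d$. By \eqref{eqn:deg}, the degree $e$ is prime to $d$ unless $d\equiv2$ mod $4$. In that case $\gcd(e,d)=2$, and the hypothesis fails only when all the $m_i$ are even. Since every curve avoids some point $o$, Theorem \ref{thm:flat} applies to all other curves in $B$.
\end{remark}

\section{Quantization in Characteristic $p$}
\label{sec:quant}

\subsection{}
In this section and the next, we fix $e\neq0$ and write $B$ for $B_o$. We work over $\mathbb F_p$, and identify each variety with its Frobenius twist. The prime $p$ is large enough in terms of $d$ and $e$. In particular, \eqref{eqn:theta} and Subsection \ref{sub:arinkin} hold modulo $p$, in all degrees at once, because after rigidifying they concern a single family. For the same reason, Serre vanishing allows us to assume that:
\begin{equation}
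\label{eqn:serre}
\Phi(\theta^p\otimes P_N)\text{ is a vector bundle of rank }p^g\text{ for every }N
\end{equation}
whenever the weights are such that this expression is defined.

\subsection{}
Put $D=\{0,1,\infty\}\subset\BP^1$, so that $\CO(1)\cong\omega(D)$. Let $\fB$ be the stack of bundles $E$ of rank $d$ and the appropriate degree, trivialized along $D$. It is acted on by $G=GL_d^3$, and $T^*\fB$ parametrizes Higgs bundles trivialized along $D$. Such an object has no automorphisms precisely when $\Hom(F,F(-3))=0$. Hence an open subspace $\widehat\fM\subset T^*\fB$ is a $G$-torsor over $\fM=\fM^e$.

Present a quasi-compact open part of $\fB$ as $[V/H]$, where $V$ is a smooth variety with commuting actions of $G$ and a general linear group $H$. Then $\widehat\fM$ is the quotient of the open subset of $\mu^{-1}(0)\subset T^*V$ on which $H$ acts freely, where $\mu$ is the moment map of $H$.

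Let $M,M'$ be $G$-equivariant line bundles on $\fB$, whose weights are congruent modulo $p$. Let $\CD(M,M')=M'\otimes D_{V,\hbar}\otimes M^{-1}$, where $D_{V,\hbar}$ is the Rees algebra of crystalline differential operators. Through the $p$-center, this is a vector bundle on $T^*V\times\BA^1_\hbar$, which restricts to $\Fr_*(M'\otimes M^{-1})$ at $\hbar=0$. For $M=M'$ and $\hbar\neq0$ it is an Azumaya algebra \cite{BMR}. Define:
$$
\widehat\CD(M,M')=\big(\CD(M,M')/\CD(M,M')\fh\big)^{\fh},\qquad
\CA(M,M')=\widehat\CD(M,M')^{\fg}
$$
where $\fh$ and $\fg$ are the Lie algebras of $H$ and $G$. These are invariants of Frobenius kernels, so they descend to coherent sheaves on $\widehat\fM\times\BA^1$ and $\fM\times\BA^1$, respectively. They do not depend on the presentation (see \cite[\S3]{BB} and \cite[\S4]{BFG}), and they can be composed. If $M'\otimes M^{-1}$ has weight $pu$, then $\CA(M,M')$ has weight $u$.

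\begin{lemma}
\label{lem:reduction}
(1) There is an open substack $\CU\subset\fM\times\BA^1$ containing $\fM\times\{0\}$, such that $\widehat\CD(M,M)$ is Azumaya over $\CU\cap\{\hbar\neq0\}$.

(2) Near $\fP^e\times\{0\}$, the sheaf $\CA(M,M')$ is a vector bundle. Its restriction to $\hbar=0$ is $\Fr_*(M'\otimes M^{-1})$.
\end{lemma}

\begin{proof}
The map $\mu$ is a submersion where $H$ acts freely. So the Chevalley--Eilenberg complex of $\CD/\CD\fh$ restricts at $\hbar=0$ to the Frobenius push-forward of a Koszul resolution. It follows that, near $\hbar=0$, the sheaf $\CD/\CD\fh$ is a vector bundle on $\mu^{-1}(0)\times\BA^1$ which deforms $\Fr_*(M'\otimes M^{-1})$. This defines $\CU$. For $M=M'$ and $\hbar\neq0$, the algebra $\widehat\CD$ is opposite to the endomorphism algebra of $\CD/\CD\fh$. The latter is a locally free module over an Azumaya algebra, so (1) follows.

For a free action, the Frobenius kernel has no higher cohomology with coefficients in an equivariant sheaf. Thus, near $\hbar=0$, taking $\fh$-invariants commutes with restricting to $\hbar=0$. The same holds for $\fg$ over $\fP^e$, where $G/\BG_m$ acts freely and the Lie algebra of $\BG_m$ acts trivially. This proves (2).
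\end{proof}

\subsection{}
\label{sub:casimir}
Let $\bar\fg\subset\fg$ be the subalgebra of total trace zero, and let $\fc=\bar\fg^*/\!/G$. The characteristic polynomials of the residues of $\phi$ define a linear surjection $B\to\fc$. Its relative dimension is $\dim B-(3d-1)=g$.

The quantum moment map $U_\hbar(\bar\fg)\to\widehat\CD(M,M)$ is compatible with $p$-centers. It sends the \textbf{Casimir algebra} $\CZ=U_\hbar(\bar\fg)^G$ to the center of $\CA(M,M)$. The left and right actions of $\CZ$ on $\CA(M,M')$ agree. Through the $p$-center, $\CZ$ is finite over $\CO(\fc)[\hbar]$. In Harish-Chandra coordinates, the corresponding map is $\lambda\mapsto\lambda^p-\hbar^{p-1}\lambda$.

For $\hbar\neq0$, a parameter $\lambda$ is \textbf{unramified} if this map is \'etale at $\lambda$. We will use the theorem of Brown and Gordon that $U_\hbar(\bar\fg)$ is Azumaya over the unramified part of its center (\cite{BG}, see also \cite[\S1]{BMR2}). Every geometric point of $\fc$ has an unramified preimage. Indeed, in each factor $\mathfrak{sl}_d$ we lift equal eigenvalues to equal numbers, and then make the trace vanish by a common shift in $\hbar\mathbb F_p$.

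Fix a closed point $b\in B$. Let $B^h$ be the strict henselization of $B\times\BA^1$ at the generic point of $b\times\BA^1$. A subscript $h$ will denote base change to $B^h$. An unramified parameter over this point gives an idempotent:
$$
\e\in\CZ\otimes_{\CO(\fc)[\hbar]}\CO(B^h)
$$
which cuts out a copy of $\CO(B^h)$, and for which $\e U_\hbar(\bar\fg)$ is Azumaya over $\bar\fg^*\times_\fc B^h$.

\begin{lemma}
\label{lem:azumaya}
The algebra $\e\CA(M,M)$ is Azumaya on $\CU_h$ (possibly zero on some connected components).
\end{lemma}

\begin{proof}
Its pull-back to $\widehat\fM$ is the centralizer of $\e U_\hbar(\bar\fg)$ in $\e\widehat\CD(M,M)\e$. Both of these algebras are Azumaya, and the centralizer of one Azumaya algebra in another is Azumaya.
\end{proof}

\subsection{}
The canonical bundle of $\fB$ is isomorphic to $\theta^{-2d}$. Let $M_0=\theta^{-d}$ be its square root. We need the quantum Hitchin Hamiltonians of Beilinson and Drinfeld \cite{BD}, in the following form:
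\begin{equation}
\label{eqn:bd}
\begin{gathered}
\text{the coordinates on }B\text{ are the symbols of commuting,}\\
G\text{-invariant global differential operators on }M_0
\end{gathered}
\end{equation}
These operators come from the Feigin--Frenkel center \cite{FF} at any point of $\BP^1\setminus D$. The symbols of that center are all the functions on the Hitchin base of the formal disc, and these restrict onto $\CO(B)$. We use \eqref{eqn:bd} only on the quasi-compact stack $\fP^e$, so it remains valid modulo large $p$.

Choose $k$ such that $\Theta=\theta\otimes P_{\CO(1)}^k$ has weight $pu$ for some integer $u$. The bundle $P_{\CO(1)}=\det E_0$ comes from $\fB$, so we may put $M_1=M_0\otimes\Theta$ and:
$$
\CA=\CA(M_0,M_0),\qquad\CA'=\CA(M_1,M_1),\qquad\CB=\CA(M_0,M_1)
$$
Thus $\CB$ is an $(\CA',\CA)$-bimodule of weight $u$. We choose $\CU$ so that it works for both $M_0$ and $M_1$.

\begin{lemma}
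\label{lem:open}
There is an open set $W\subset B^\circ\times\BA^1$ containing $B^\circ\times\{0\}$, with the following properties.
\begin{enumerate}
\item The stack $\fP^e\times_BW$ lies in $\CU$, and $\CA,\CA',\CB$ are vector bundles on it.

\item The algebra $\pi_*\CA$ is commutative, and $\widetilde B=\Spec\pi_*\CA$ is smooth and irreducible. It is finite flat of degree $p^g$ over $W\times_{\fc\times\BA^1}\Spec\CZ$.

\item Every point of $W$ has an \'etale neighborhood with a section $\sigma$ such that $R^{>0}\pi_*(\CB\otimes\Delta^{-u})=0$. There is a section $s$ of $\CB\otimes\Delta^{-u}$ on this neighborhood, such that $a\mapsto sa$ is an isomorphism $\CA\to\CB\otimes\Delta^{-u}$ at the generic point of each fiber.

\item Over the generic point of $W$, the sheaves $\CA,\CA',\CB$ are locally free of rank $p^{2g}$ over $\CO\otimes_{\CO(\fc)[\hbar]}\CZ$. Under right multiplication, $\CA$ and $\CB$ are locally free of rank $p^g$ on $\fP^e\times_B\widetilde B$ there.

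\item Let $\CA_\beta,\CB_\beta$ be the fibers of these bundles over a geometric generic point $\beta$ of $\widetilde B$. Then $c_1(\CA_\beta)$ is numerically trivial, and $\Phi^{-1}(\CB_\beta^\vee)$ is a line bundle of class $p\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We check each statement at $\hbar=0$ and spread it out, using that $\pi$ is proper. Part (1) is Lemma \ref{lem:reduction}.

For (2), the algebra $\pi_*\CA/\hbar$ embeds in $\Fr_*\CO_{B^\circ}$, and the embedding is onto by \eqref{eqn:bd}. So, near $\hbar=0$, the algebra $\pi_*\CA$ is generated by the commuting Hamiltonians, and $\widetilde B$ is a flat deformation of $B^\circ$. At $\hbar=0$, the last map in (2) is the relative Frobenius of $B^\circ\to\fc$.

For (3), the sheaf $\CB\otimes\Delta^{-u}$ restricts at $\hbar=0$ to $\Fr_*(\Theta\otimes\Delta^{-pu})$. The line bundle $\Theta\otimes\Delta^{-pu}$ is a translate of the bundle $\theta$ on $\fP^{g-1}$. So the higher direct images vanish by \eqref{eqn:theta}, and we take for $s$ a lift of the theta section.

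For (4), restrict to smooth curves. At $\hbar=0$, our sheaves are push-forwards of line bundles under the Frobenius relative to $\fc$, or to $B$. The maps to $\fc$ and $B$ are smooth, of relative dimensions $2g$ and $g$.

The fibers in (5) therefore specialize to $\Fr_*\CO$ and $\Fr_*\theta$ on a Jacobian, up to translation. The Fourier--Mukai transform exchanges push-forward by an isogeny with pull-back by the dual isogeny \cite{Mu}. So $\Fr_*\CO$ is homogeneous, and the transform of $\Fr_*\theta$ is the pull-back by Verschiebung of a line bundle of class $-\theta$. This pull-back has class $-p\theta$. By Serre duality, $\Phi^{-1}((\Fr_*\theta)^\vee)$ is its inverse. Being a line bundle is an open condition, and numerical classes are locally constant.
\end{proof}

\section{The Splitting Bundles}
\label{sec:split}

\subsection{}
Let $K$ be the function field of $B^h$, and let $B^\flat\subset B^h$ be the preimage of $W$. The complement of $B^\flat$ has codimension at least $2$. Indeed, a divisor of $B\times\BA^1$ which contains $b\times\BA^1$ meets $\hbar=0$ in a divisor of $B$, and hence meets $W$. We write $\fP^w_\flat$ for the base change of $\fP^w$ to $B^\flat$.

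We will use the following standard fact twice. On a regular scheme, let $A$ be an Azumaya algebra of rank $r^2$. Then:
\begin{equation}
\label{eqn:free}
\text{a reflexive }A\text{-module of rank }r\text{ is locally free}
\end{equation}
because \'etale locally it is the standard module tensored with a reflexive sheaf of rank one. We call such a module a \textbf{splitting} of $A$.

\begin{lemma}
\label{lem:brauer}
(1) An Azumaya algebra defined on $\CC_h$ outside codimension $2$ splits on the generic fiber $\CC_K$.

(2) The map $\Br(K)\to\Br(\CC_K)$ is injective.

(3) A numerically trivial line bundle on $\fP^w_K$ of weight $k$ equals $P_N$, for some line bundle $N$ of degree $k$ on $\CC_h$.
\end{lemma}

\begin{proof}
The scheme $\CC_h$ is regular, so by purity \cite{C} the Brauer class in (1) extends to $\CC_h$. Its trivializations form a smooth stack over $B^h$ with nonempty fibers, since $H^2(\CO)$ and $H^2(\BG_m)$ vanish on a curve over an algebraically closed field. This stack has a section, because $B^h$ is strictly henselian.

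A class in the kernel of (2) is killed by $d$. Its residues vanish, because the fibers of $\CC_h$ in codimension one are geometrically integral. By purity it lies in $\Br(B^h)=0$.

By the autoduality of Jacobians, the bundle in (3) determines a $K$-point of $\Pic^k(\CC_K)$. The obstruction to representing this point by a line bundle lies in the kernel of (2). Finally, a line bundle on $\CC_K$ extends to the regular scheme $\CC_h$.
\end{proof}

\begin{proposition}
\label{prop:split}
The algebra $\e\CA$ has a splitting $S$ of weight $0$ on $\fP^e_\flat$, such that $c_1(S)$ is numerically trivial on the generic fiber.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:azumaya} and \ref{lem:open}, the algebra $\e\CA$ is Azumaya of rank $p^{2g}$. Let $\e\widetilde B$ be the part of $\widetilde B\times_WB^\flat$ cut out by $\e$. It has degree $p^g$ over $B^\flat$. For each geometric generic point $\beta$ of $\e\widetilde B$, the bundle $\CA_\beta$ is a splitting with numerically trivial $c_1$.

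On the variety $\Pic^e(\CC_K)$, the isomorphism classes of such splittings form a torsor $T$ under the Jacobian. This torsor has points over all the generic points of $\e\widetilde B$, whose degrees add up to $p^g$. Hence $p^g[T]=0$.

Consider the map $a(y)=\CO(ey)$, from the smooth locus of $\CC\times_BB^\flat$ to $\fP^e_\flat$. By Lemma \ref{lem:brauer}(1), the algebra $a^*\e\CA$ has a splitting on $\CC_K$. Comparing pull-backs of splittings with this one gives a map $T\to\Pic^k(\CC_K)$ for some $k$. It is equivariant for multiplication by $e$ on the Jacobian, so $e[T]=[\Pic^k(\CC_K)]$. The latter class is killed by $d$. Since $p$ does not divide $de$, we conclude that $T$ has a $K$-point.

The obstruction to representing this point by a splitting is a class in $\Br(K)$, whose pull-back is the class of $\e\CA$. It vanishes on $\CC_K$, and hence vanishes by Lemma \ref{lem:brauer}(2). We now extend the splitting from the generic fiber to a reflexive module, and apply \eqref{eqn:free}.
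\end{proof}

\subsection{}
Define $S'=\e\CB\otimes_{\e\CA}S$. It is a vector bundle of rank $p^g$ and weight $u$ on $\fP^e_\flat$. It is a module over the Azumaya algebra $\e\CA'$, which has rank $p^{2g}$. Therefore:
\begin{equation}
\label{eqn:end}
\e\CA'=\End(S'),\qquad\e\CB=S'\otimes S^\vee
\end{equation}

\begin{proposition}
\label{prop:key}
There is a line bundle $\CL$ on $\fP^{-u}_\flat$, of weight $-e$ and class $p\theta$, such that $S'^\vee\cong\Phi(\CL)$.
\end{proposition}

\begin{remark}
On the generic fiber, this follows from Lemma \ref{lem:open}(5). The content of the proposition lies over the discriminant, where a vector bundle has many extensions. We single out the right one by comparing $S'$ with $S$, whose transform has finite support.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $\CG=\Phi^{-1}(S'^\vee)$. It lies in $D^{\leq0}$, since $\CP^\vee$ is flat and the fibers have dimension $g$. For a geometric generic point $\beta$ of $\e\widetilde B$, we have:
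$$
\CA_\beta=S\otimes(S^\vee)_\beta,\qquad\CB_\beta=S'\otimes(S^\vee)_\beta
$$
The first formula shows that $(S^\vee)_\beta$ is a numerically trivial line bundle. The second then shows that $\CG$ is a line bundle of class $p\theta$ on the generic fiber. Let $\CL$ be the reflexive hull of $H^0(\CG)$. It is a line bundle, because $\fP^{-u}_\flat$ is regular.

By Lemma \ref{lem:brauer}(3), we have $\CL=\theta^p\otimes P_N$ on the generic fiber. The same holds over $B^\flat$, since the fibers are integral and $\Pic(B^\flat)=0$. By \eqref{eqn:serre}, the map $\CG\to\CL$ induces a map of vector bundles of rank $p^g$:
$$
f:S'^\vee\longrightarrow\Phi(\CL)
$$
which is an isomorphism on the generic fiber. It is enough to show that $f$ is an isomorphism at the generic point of the fiber over each codimension one point of $B^\flat$. Let $R$ be the strict henselization at such a point. Over $R$, we rigidify by the section $\sigma$ of Lemma \ref{lem:open}(3), and regard all our sheaves as sheaves on $\bar J_R$.

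\emph{Step 1: the transform of $S^\vee$.} Since $\widetilde B$ is smooth, $\e\widetilde B\times_{B^\flat}\Spec R$ is the spectrum of a product of discrete valuation rings $R_i$. The bundle $S^\vee$ is a direct sum of maximal Cohen--Macaulay sheaves on the schemes $\bar J_{R_i}$. On the generic fiber, the $i$-th summand is a numerically trivial line bundle. So it corresponds to a point of the Jacobian, which extends to a point $y_i\in\bar J(R_i)$.

The scheme $\bar J_{R_i}$ is normal, and its special fiber is an integral principal divisor. Hence two reflexive sheaves of rank one on it which agree on the generic fiber are isomorphic. It follows that the $i$-th summand is the restriction of $\CP$ to $y_i$. Therefore:
$$
S^\vee=\Phi(\CQ),\qquad\text{where }\CQ=\bigoplus_iy_{i*}\CO_{\Spec R_i}
$$

\emph{Step 2: $\CG$ is locally free near the support of $\CQ$.} By \eqref{eqn:end}:
$$
\RHom(\CG,\CQ)=\RHom(S'^\vee,S^\vee)=R\Gamma(\e\CB)
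$$
and this is concentrated in degree $0$, by Lemma \ref{lem:open}(3). Suppose that $\CG$ is not locally free at the closed point $y$ of some $y_i$. Then the largest $k$ with $\Ext^k(\CG,\CO_y)\neq0$ is positive. The functor $\Ext^k(\CG,-)$ is right exact on modules over the local ring at $y$. So $\Ext^k(\CG,\CQ)\neq0$, a contradiction.

\emph{Step 3: conclusion.} The section $s$ gives a map $S\to S'$, which is an isomorphism at the generic point of the special fiber. Its dual $S'^\vee\to S^\vee$ is the transform of a map $\CG\to\CQ$. By Step 2, the map $\CG\to\CL$ is an isomorphism near the support of $\CQ$. So $\CG\to\CQ$ factors through $\CL$, and we obtain a factorization:
$$
S'^\vee\stackrel{f}\longrightarrow\Phi(\CL)\longrightarrow S^\vee
$$
All three bundles have the same rank, and the composition is invertible at the generic point of the special fiber. Hence so is $f$.
\end{proof}

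\subsection{}
We can now leave the integral locus. Let $q:Z\to\fM^e$ and $Y$ be the reductions modulo $p$ of the objects in Subsection \ref{sub:z}. Let $e'$ be the degree of the sheaves in $Y$.

\begin{proposition}
\label{prop:extend}
Let $\Lambda$ be a line bundle on $\fP^{e'}_\flat$ of weight $-e$ and class $p\theta$. Then $q^*\Phi(\Lambda)$ extends to a vector bundle on $Z_h$.
\end{proposition}

\begin{proof}
The degrees of line bundles on $\CC_h$ form a subgroup $m\mathbb Z$, with $m$ dividing $d$. Apply Lemma \ref{lem:brauer}(3) to $\Lambda\otimes\theta^{-p}$ and to $\CL\otimes\theta^{-p}$. The weights of these two bundles are divisible by $m$, and they differ by $p(e'+u)$. So $m$ divides $e'+u$, and a translation identifies $\fP^{-u}_\flat$ with $\fP^{e'}_\flat$. By \eqref{eqn:swap}, transporting $\CL$ in this way only twists $\Phi(\CL)$ by a line bundle.

Applying Lemma \ref{lem:brauer}(3) again, we get $\Lambda=\CL\otimes P_N$, where $N$ has total degree $0$ on $\CC_h$. By \eqref{eqn:swap}, \eqref{eqn:end} and Proposition \ref{prop:key}:
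\begin{equation}
\label{eqn:endo}
\End\big(q^*\Phi(\Lambda)\big)\cong(t_N\circ q)^*(\e\CA')^{\mathrm{op}}\qquad\text{over }B^\flat
\end{equation}
Twisting by $N$ preserves the condition $\Hom(F,F(-3))=0$. So the map $t_N\circ q$ is defined on all of $Z_h$, and we claim that it lands in $\CU_h$.

Since $Z_h$ is proper over $B^h$, it suffices to check this on the closed fiber. Choose a line bundle $N_0$ on the curve $\CC_b$ over $\overline{\mathbb F}_p$, with the same multidegree as $N$. By the last property in Subsection \ref{sub:z}, the maps $t_N\circ q$ and $t_{N_0}\circ q$ have the same image on geometric points of the closed fiber. The preimage of $\CU$ under $t_{N_0}\circ q$ is an open subset of $Z_b\times\BA^1$ which contains $Z_b\times\{0\}$. As $Z_b$ is proper, it contains the whole fiber over the generic point of $\BA^1$. This proves the claim.

By Lemma \ref{lem:azumaya}, the right side of \eqref{eqn:endo} is therefore an Azumaya algebra on the regular scheme $Z_h$. It acts on the reflexive extension of $q^*\Phi(\Lambda)$, which is locally free by \eqref{eqn:free}.
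\end{proof}

\subsection{}
\label{sub:proofflat}
\begin{proof}[Proof of Theorem \ref{thm:flat}]
We start in characteristic $0$, where everything is defined over $\mathbb Q$. The curves which satisfy the hypothesis form an open set. So if the theorem fails, there is a point $z\in Z(\overline{\mathbb Q})$ over such a curve $C$ with:
$$
\mathcal T:=\Tor_1^{\CO_Z}(\CP_Z,\CO_z)\neq0
$$
Here $\mathcal T$ is a sheaf on the fiber $Y_C$. Put $m=\gcd(m_i)$. The curve $C$ carries a line bundle $N$ of degree $m$, and $N$ extends over an \'etale neighborhood of $C$ in $B$. We restrict to this neighborhood.

Both $e$ and $\chi'$ are prime to $m$. So there is an integer $k_0$ prime to $d$ with $k_0\chi'\equiv e$ mod $m$. For a prime $p\equiv k_0$ mod $d$, define a line bundle on $Y$ by:
$$
\Lambda_p=\theta^{k_0}\otimes P_N^{(k_0\chi'-e)/m}\otimes L^{(p-k_0)/d}
$$
where $L$ is the relatively ample bundle \eqref{eqn:ample}. It has weight $-e$ and class $p\theta$. By Dirichlet's theorem, $p$ can be taken arbitrarily large.

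Spread all these data over a ring of $S$-integers, and reduce modulo a prime above $p$. For $p$ large, the reduction of $\CP_Z$ is still the push-forward of its restriction to $B^\circ$. The formation of the sheaves $\Tor_i^{\CO_Z}(\CP_Z,\CO_z)$ also commutes with reduction. Serre's theorems apply uniformly over the base ring, since only the exponent of $L$ varies with $p$. They show that $\CP_Z\otimes\Lambda_p$ has no higher direct images on $Z$, and that its direct image $\mathcal V$ satisfies:
$$
\Tor_1(\mathcal V,\CO_z)=H^0(Y_C,\mathcal T\otimes\Lambda_p)\neq0
$$
On the other hand, $\mathcal V$ is the reflexive extension of $q^*\Phi(\Lambda_p)$. Take $b$ to be the reduction of $C$. By Proposition \ref{prop:extend}, the sheaf $\mathcal V$ becomes locally free after the flat base change to $B^h$. So it is locally free at $z$, a contradiction.
\end{proof}

\section{Double Curves}
\label{sec:double}

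\subsection{}
We return to characteristic $0$. To a curve $C=\sum_{i=1}^sm_iC_i$ with $\deg C_i=d_i$, we attach the \textbf{margin}:
$$
\nu(C)=(3d-1)-\sum_{i=1}^s(3d_i-1)=3\sum_{i=1}^s(m_i-1)d_i+s-1
$$
It is positive if $C$ is not integral. Let $Y=M(d,\chi')$. We choose $X$ and a complex $\CK$ on $X\times_BY$ as follows.

\begin{itemize}
\item If $d\not\equiv2$ mod $4$, then $X=M(d,\chi)$ is arbitrary and $\CK=\CP_X$.

\item If $d\equiv2$ mod $4$, then $X=M(d,-1)$ and $\CK=\tau_{\leq d}\,Rj_*j^*\CP_X$. Here $j$ is the inclusion of the complement of the locus $B_2\subset B$ of \textbf{double curves}, those with all $m_i$ even.
\end{itemize}

For $x\in X$, we write $\CK_x$ for the derived restriction of $\CK$ to $x\times Y_{\pi(x)}$.

\begin{proposition}
\label{prop:amp}
The complex $\CK$ is bounded and coherent. For each non-integral curve $C$ there is an integer $a\geq0$, with $4a<\nu(C)$, such that $\CK_x\in D^{[-a,a]}$ for all $x\in X_C$.
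\end{proposition}

\subsection{}
By Remark \ref{rem:parity}, we may take $a=0$ unless $d\equiv2$ mod $4$ and $C\in B_2$. So assume that $d\equiv2$ mod $4$. The sheaves $F_1$ of Subsection \ref{sub:higgs} have degree $g-3\equiv\frac d2-2$ mod $d$, which is prime to $d$. By Theorem \ref{thm:flat}, the sheaf $\CP_\CH$ is flat over all of $\CH$. Over $B_o$, put:
$$
\CE=R(\rho\times\mathrm{id}_Y)_*\CP_\CH
$$
Suppose that $\rho^{-1}(x)$ has dimension $r-1$. Since $\CH$ and $X$ are smooth of the same dimension, the complex $\CO_\CH\otimes^L_{\CO_X}k(x)$ lies in degrees $[1-r,0]$. As $\CP_\CH$ is flat over $\CH$, we get:
\begin{equation}
\label{eqn:ampe}
\CE_x\in D^{[1-r,\,r-1]}
\end{equation}
We also recall a form of the Auslander--Buchsbaum formula. Let $x\in X$ be a point of codimension $c$, not necessarily closed. For a bounded complex $\CG$ on $X\times_BY$:
\begin{equation}
\label{eqn:depth}
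\CG_x\in D^{\geq-a}\quad\Longrightarrow\quad R\Gamma_{\mathfrak m_x}\big(\CG\otimes\CO_{X,x}\big)\in D^{\geq c-a}
\end{equation}

\begin{lemma}
\label{lem:hecke}
Let $E'_0$ be the rank $d$ bundle on $Y$ with fibers $F'|_\ell$. Over $B_o$, we have $\CE\cong\CK\otimes E_0'^\vee$.
\end{lemma}

\begin{proof}
First restrict to the open set where the curve is integral and both $F$ and $F'$ are invertible. There, $\CH$ parametrizes the points $\xi\in C\cap\ell$, and \eqref{eqn:poincare} gives:
$$
\CP(F_1,F')=\CP(F,F')\otimes(F'|_\xi)^{-1}
$$
The cover $\CC\cap\ell\to B_o$ is given by one monic equation, so its relative dualizing sheaf is trivial. Hence $\CE=\CP\otimes E_0'^\vee$ on this open set. Its complement has codimension at least $2$, in both $X\times_BY$ and $\CH\times_BY$. Therefore $H^0(\CE)=\CP_X\otimes E_0'^\vee$ everywhere.

We claim that $\CG=\tau_{\geq1}\CE$ vanishes away from $B_2$. If not, let $x\in X$ be a generic point of the image of its support, not lying over $B_2$. Then $\rho^{-1}(x)$ has dimension $r-1\geq1$, so $x$ has codimension $c\geq r^2-1$. After localizing at $x$, we have $\CG=R\Gamma_{\mathfrak m_x}\CG$. By \eqref{eqn:ampe} and \eqref{eqn:depth}, the local cohomology of $\CE$ lies in degrees $\geq r^2-r$. The local cohomology of the flat sheaf $H^0(\CE)$ lies in degrees $\geq r^2-1$. So $\CG\in D^{\geq r^2-r}$. But $\CG\in D^{\leq r-1}$, and thus $\CG=0$.

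It remains to show that $\CE=\tau_{\leq d}\,Rj_*j^*\CE$. The locus $B_2$ has codimension $\frac38d^2+\frac34d\geq2d+1$, and $r\leq d$ everywhere. By \eqref{eqn:ampe} and \eqref{eqn:depth}, the local cohomology of $\CE$ along $B_2$ vanishes in degrees $\leq d+1$. Since $\CE\in D^{\leq d-1}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:amp}]
Lemma \ref{lem:hecke} shows that $\CK$ is bounded and coherent. Let $F\in X_C$ correspond to the point $x$, and let $\xi$ be any point of $C$. Choose coordinates such that $o\notin C$ and $\xi\in\ell$. \'Etale locally on $B$, both sides of Lemma \ref{lem:hecke} split according to the points of $C\cap\ell$. The argument for \eqref{eqn:ampe}, applied to the summand which belongs to $\xi$, gives:
$$
\CK_x\in D^{[1-r,\,r-1]},\qquad r=\dim F|_\xi
$$
If $\xi$ is a general point of $C_i$, then $r\leq m_i$. Let $C\in B_2$, and let $m_0\geq2$ be the smallest multiplicity. If $\sum d_i\geq2$, then $\nu(C)\geq6(m_0-1)$, and we may take $a=m_0-1$.

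The remaining case is that $C$ is $d$ times a line. Let $t$ be the equation of this line, and consider the exact sequence:
$$
0\to F_{\mathrm{sub}}(-1)\to F(-1)\stackrel{t}\longrightarrow F\to F_{\mathrm{quo}}\to0
$$
The outer terms are sheaves of rank $r$ on the line, and $\chi(F_{\mathrm{quo}})-\chi(F_{\mathrm{sub}})=d-r$. Since $F$ is stable with $\chi(F)=-1$, each line bundle summand of $F_{\mathrm{sub}}$ has $\chi\leq-1$, and each one of $F_{\mathrm{quo}}$ has $\chi\geq0$. Hence $d-r\geq r$. We may take $a=\frac d2-1$, because $2d-4<3(d-1)=\nu(C)$.
\end{proof}

\section{The Equivalence}
\label{sec:equiv}

\subsection{}
Let $\Psi:D^b(X)\to D^b(Y)$ be the functor with kernel $\CK$. Over $B^\circ$, it is Arinkin's equivalence. For a curve $C=\sum m_iC_i$, let $g_i$ be the genus of the normalization of $C_i$, and put $g_{\mathrm{ab}}=\sum g_i$. The integral plane curves of degree $d_i$ and geometric genus $g_i$ form a family of dimension at most $3d_i+g_i-1$ (see \cite{Ha}). So the curves with the same numbers $(m_i,d_i,g_i)$ as $C$ form a family of dimension at most:
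\begin{equation}
\label{eqn:severi}
3d-1-\nu(C)+g_{\mathrm{ab}}
\end{equation}
The next lemma adapts an argument of \cite{A} to arbitrary curves.

\begin{lemma}
\label{lem:support}
The set $\Sigma_C$ of pairs $(x_1,x_2)\in X_C\times X_C$ with $\RHom_Y(\CK_{x_1},\CK_{x_2})\neq0$ has dimension at most $2g-g_{\mathrm{ab}}$.
\end{lemma}

\begin{proof}
Let $\fJ\to B$ be the smooth stack of line bundles which have degree zero on every component. It acts on $X$ and $Y$. Formula \eqref{eqn:poincare} defines a line bundle $P$ on $X\times_B\fJ$. Let $\alpha:\fJ\times_BY\to Y$ be the action. Over $B^\circ$, we have:
$$
(\mathrm{id}_X\times\alpha)^*\CK\cong P\otimes\CK\qquad\text{on }X\times_B\fJ\times_BY
$$
This isomorphism extends over $B$, since the operations which define $\CK$ commute with smooth pull-back. Restricting to $x\in X_C$, we get $\alpha^*H^i(\CK_x)\cong P_x\boxtimes H^i(\CK_x)$ on $\fJ_C\times Y_C$.

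Let $(x_1,x_2)\in\Sigma_C$. By the standard spectral sequences, some group $U=\Ext^k_{Y_C}(H^i\CK_{x_1},H^{i'}\CK_{x_2})$ is nonzero. It is finite-dimensional. Pulling back along the automorphism $(\mathrm{pr}_1,\alpha)$ of $\fJ_C\times Y_C$ gives:
$$
U\otimes\CO\cong U\otimes P_{x_2}\otimes P_{x_1}^{-1}
$$
Taking determinants, we see that $P_{x_2}\otimes P_{x_1}^{-1}$ is a torsion line bundle on the group $J_C=\Pic^0(C)$.

This group is an extension of the abelian variety $A=\prod_i\mathrm{Jac}(\widetilde C_i)$ by a connected affine group, where $\widetilde C_i$ is the normalization. The kernel of $\Pic(A)\to\Pic(J_C)$ is finitely generated. For $N\in J_C$, the line bundle $P_{Nx}\otimes P_x^{-1}$ depends additively on the class of the sheaf $x$ in the Grothendieck group of $C$. This class is $\sum m_i[\CO_{\widetilde C_i}]$ plus classes of points, and points contribute trivially. So $P_{Nx}\otimes P_x^{-1}$ is pulled back from $A$, where it is the image of $N$ under:
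$$
J_C\longrightarrow A\stackrel{\oplus m_i}\longrightarrow A\cong A^\vee
$$
Thus, if both $(x_1,x_2)$ and $(x_1,Nx_2)$ lie in $\Sigma_C$, the image of $N$ in $A$ lies in a fixed countable subgroup. It follows that the fibers of the map:
$$
J_C\times\Sigma_C\longrightarrow X_C\times X_C,\qquad(N,x_1,x_2)\mapsto(x_1,Nx_2)
$$
have dimension at most $\dim J_C-g_{\mathrm{ab}}$. The target has dimension $2g$, which gives the bound.
\end{proof}

\subsection{}
We will use the intersection theorem in the form of \cite[\S5]{BM}. Suppose that a complex on a smooth variety has derived fibers in an interval of length $k$, at the general point of an irreducible component of its support. Then that component has codimension at most $k$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\CR$ be the kernel on $X\times X$ of the composition of $\Psi$ with its right adjoint. Its derived fiber at $(x_1,x_2)$ is $\RHom_Y(\CK_{x_1},\CK_{x_2})[n]$, up to a line. So $\CR$ is supported on $X\times_BX$. The unit of adjunction is a map $\CO_{\mathrm{diag}}\to\CR$, and it is an isomorphism over $B^\circ$.

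Suppose that the support of $\CR$ has a component $\Sigma$ which is not contained in the diagonal. Its general point lies over a non-integral curve $C$. By \eqref{eqn:severi} and Lemma \ref{lem:support}:
$$
\dim\Sigma\leq\big(3d-1-\nu(C)+g_{\mathrm{ab}}\big)+\big(2g-g_{\mathrm{ab}}\big)=n-\nu(C)
$$
So $\Sigma$ has codimension at least $n+\nu(C)$. On the other hand, $Y$ is smooth of dimension $n$. By Proposition \ref{prop:amp}, the derived fibers of $\CR$ over $C$ lie in degrees $[-n-2a,2a]$. The intersection theorem gives $\nu(C)\leq4a$, a contradiction. Hence $\CR$ is supported on the diagonal.

Now suppose that the cone of the unit is nonzero. Take a component of its support, with general point over a curve $C$, which is again non-integral. This component lies in the diagonal, so by \eqref{eqn:severi} its codimension is at least:
$$
n+\nu(C)+g-g_{\mathrm{ab}}\geq n+4a+2
$$
Here we used that $g_{\mathrm{ab}}<g$ for a non-integral curve. The derived fibers of the cone lie in degrees $[-n-2a-1,2a]$, which contradicts the intersection theorem. So the unit is an isomorphism, and $\Psi$ is fully faithful.

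The canonical bundle of $Y$ is pulled back from $B$, and each $\CK_x$ is a complex on a fiber of $\pi$. Therefore $\CK_x\otimes\omega_Y\cong\CK_x$. By Bridgeland's criterion \cite[Proposition 7.11]{Hu}, the functor $\Psi$ is an equivalence. It is $B$-linear, since its kernel lives on the fiber product.

If $d\not\equiv2$ mod $4$, then $X$ was arbitrary and $\CK=\CP_X$. This sheaf is flat over $X$ by Theorem \ref{thm:flat}, and over $Y$ by symmetry. If $d\equiv2$ mod $4$, then every $M(d,\chi')$ is derived equivalent to $M(d,-1)$ over $B$, and we compose two such equivalences.
\end{proof}

\begin{thebibliography}{BMR2}

\bibitem[A]{A} D. Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013), 363--388.

\bibitem[BD]{BD} A. Beilinson, V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint, \S\S2--3.

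\bibitem[BB]{BB} R. Bezrukavnikov, A. Braverman, \emph{Geometric Langlands correspondence for $\CD$-modules in prime characteristic: the $GL(n)$ case}, Pure Appl. Math. Q. 3 (2007).

\bibitem[BFG]{BFG} R. Bezrukavnikov, M. Finkelberg, V. Ginzburg, \emph{Cherednik algebras and Hilbert schemes in characteristic $p$}, Represent. Theory 10 (2006).

\bibitem[BMR]{BMR} R. Bezrukavnikov, I. Mirkovi\'c, D. Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. 167 (2008).

\bibitem[BMR2]{BMR2} R. Bezrukavnikov, I. Mirkovi\'c, D. Rumynin, \emph{Singular localization and intertwining functors for reductive Lie algebras in prime characteristic}, Nagoya Math. J. 184 (2006).

\bibitem[BT]{BT} R. Bezrukavnikov, R. Travkin, with an appendix with T.-H. Chen and X. Zhu, \emph{Quantization of Hitchin integrable system via positive characteristic}, arXiv:1603.01327.

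\bibitem[BM]{BM} T. Bridgeland, A. Maciocia, \emph{Fourier--Mukai transforms for K3 and elliptic fibrations}, J. Algebraic Geom. 11 (2002).

\bibitem[BG]{BG} K. A. Brown, I. Gordon, \emph{The ramification of centres: Lie algebras in positive characteristic and quantised enveloping algebras}, Math. Z. 238 (2001).

\bibitem[C]{C} K. \v{C}esnavi\v{c}ius, \emph{Purity for the Brauer group}, Duke Math. J. 168 (2019).

\bibitem[FF]{FF} B. Feigin, E. Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Internat. J. Modern Phys. A 7, Suppl. 1A (1992).

\bibitem[G]{G} M. Groechenig, \emph{Moduli of flat connections in positive characteristic}, arXiv:1201.0741.

\bibitem[Ha]{Ha} J. Harris, \emph{On the Severi problem}, Invent. Math. 84 (1986).

\bibitem[Hu]{Hu} D. Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

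\bibitem[LP]{LP} J. Le Potier, \emph{Faisceaux semi-stables de dimension 1 sur le plan projectif}, Rev. Roumaine Math. Pures Appl. 38 (1993).

\bibitem[L]{L} M. Li, \emph{Construction of the Poincar\'e sheaf on the stack of rank two Higgs bundles of $\BP^1$}, preprint.

\bibitem[LMP]{LMP} W. Lim, M. Moreira, W. Pi, \emph{Cohomological $\chi$-dependence of ring structure for the moduli of one-dimensional sheaves on $\BP^2$}, arXiv:2305.14193.

\bibitem[MS]{MS} D. Maulik, J. Shen, \emph{Cohomological $\chi$-independence for moduli of one-dimensional sheaves and moduli of Higgs bundles}, Geom. Topol. 27 (2023).

\bibitem[MRV]{MRV} M. Melo, A. Rapagnetta, F. Viviani, \emph{Fourier--Mukai and autoduality for compactified Jacobians, II}, Geom. Topol. 23 (2019).

\bibitem[Mu]{Mu} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).

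\bibitem[Ne]{Ne} A. Negu\c{t}, \emph{Moduli of flags of sheaves and their $K$-theory}, Algebr. Geom. 2 (2015).

\bibitem[PT]{PT} T. P\u{a}durariu, Y. Toda, \emph{Quasi-BPS categories for Higgs bundles}, preprint, 2024.

\bibitem[So]{So} A. Soucaris, \emph{The ampleness of the theta divisor on the compactified Jacobian of a proper and integral curve}, Compositio Math. 93 (1994).

\bibitem[T]{T} Y. Toda, \emph{The Dolbeault geometric Langlands-type conjecture for smooth surfaces}, arXiv:2611.33778.

\bibitem[T2]{T2} Y. Toda, \emph{A proof of Dolbeault geometric Langlands for $\mathrm{GL}_2$ with reduced spectral curves}, arXiv:2602.09359.

\bibitem[T3]{T3} Y. Toda, \emph{The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus}, arXiv:2606.28878.

\bibitem[Tr]{Tr} R. Travkin, \emph{Quantum geometric Langlands correspondence in positive characteristic: the $GL(N)$ case}, arXiv:1110.5707.

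\bibitem[W]{W} M. Woolf, \emph{Nef and effective cones on the moduli space of torsion sheaves on the projective plane}, arXiv:1305.1465.

\end{thebibliography}

\end{document}
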